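\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\K{\mathcal{K}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Commutators with one factor fixed]{Commutators close to the identity\\ with one factor fixed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a bounded operator $D$ on an infinite dimensional Hilbert space, let $c_D(\eps)$ be the infimum of $\|X\|$ over all $X$ with $\|[D,X]-1\|\leq\eps$. We determine, up to constants, all functions that arise in this way. Given a non-decreasing sequence $(M_k)$, there is a single $D$ with $c_D(2^{-k})\leq M_k$ for all $k$ if and only if $\sum_k 1/M_k<\infty$. The least norm of such a $D$ is comparable to this sum, and one can also arrange the reverse bound $M_k\leq Cc_D(2^{-k-C})$. This strengthens both Popa's lower bound and Tao's upper bound for commutators close to the identity, in which $D$ varies with $\eps$. For that problem we show that the least value of $\|D\|\|X\|$ lies between $(2-o(1))\log\frac1\eps$ and $125\log\frac1\eps$ for small $\eps$, and that the asymptotic constants are the same for Hilbert space as for arbitrary Banach algebras.
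\end{abstract}

\maketitle

\section*{Introduction}

Let $H$ be an infinite dimensional Hilbert space over $\R$ or $\C$. We write $B(H)$ for its algebra of bounded operators, $1$ for the identity, and $[D,X]\coloneqq DX-XD$. The equation $[D,X]=1$ has no solution in $B(H)$, or in any unital Banach algebra (Wintner \cite{wintner}, Wielandt \cite{wielandt}), but by the work of Brown and Pearcy \cite{bp} it has approximate solutions in $B(H)$ to any accuracy. Their size is measured by
$$ \Pi(\eps)\coloneqq\inf\{\|D\|\|X\| : D,X\in B(H),\ \|[D,X]-1\|\leq\eps\}.$$
Popa \cite{popa} proved that $\Pi(\eps)\geq\frac12\log\frac1\eps$. Tao \cite{tao} proved that $\Pi(\eps)=O(\log^5\frac1\eps)$, and expected Popa's bound to give the true order. We understand that the exponent $5$ was lowered to $4$ in an unpublished note of Bilich. Tao's theorem was extended to a class of $C^*$-algebras in \cite{kj}, and an ordered version of the problem is studied in \cite{dk}. Implied constants in the $O(\cdot)$ notation are absolute unless indicated otherwise.

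In Tao's construction both operators change with $\eps$. However, Anderson \cite{anderson} showed that there is a \emph{single} operator $D$ for which $1$ lies in the norm closure of $\{[D,X]:X\in B(H)\}$; see also \cite{herrero}. One can therefore ask for the possible behaviour of the \emph{cost function}
$$ c_D(\eps)\coloneqq\inf\{\|X\| : \|[D,X]-1\|\leq\eps\}\in[0,\infty],$$
where $\inf\emptyset=\infty$. Our main result answers this question up to constants. We use the convention $1/\infty=0$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following properties.
\begin{itemize}
\item[(i)] For every $D$ in $B(H)$, or in any complex unital Banach algebra,
$$ \sum_{k=1}^\infty\frac1{c_D(2^{-k})}\leq24\|D\|.$$
\item[(ii)] Conversely, let $0<M_1\leq M_2\leq\dots\leq\infty$ satisfy $\sum_k1/M_k<\infty$. Then there exists $D\in B(H)$ with $\|D\|\leq C\sum_k1/M_k$ such that
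$$ c_D(2^{-k})\leq M_k\leq C\,c_D(2^{-k-C})\qquad\text{for all }k\geq1.$$
\end{itemize}
\end{theorem}

The condition $\sum_k1/M_k<\infty$ is the one in the Denjoy--Carleman theorem \cite[\S1.3]{hormander}. The special case in which $M_k=1$ for $k\leq n$ and $M_k=\infty$ for $k>n$ shows that $\Pi(\eps)$ has order $\log\frac1\eps$. With $D$ fixed, this rate is just out of reach:

\begin{corollary}\label{rates}
For each $p>1$ there is $D\in B(H)$ such that $c_D(\eps)$ is comparable to $\log\frac1\eps\,(\log\log\frac1\eps)^p$ as $\eps\to0$. The same is true of $\log^p\frac1\eps$ for $p>1$, and of $\eps^{-p}$ for $p>0$. On the other hand, every $D\in B(H)$ satisfies
$$ \lim_{\eps\to0}\frac{c_D(\eps)}{\log\frac1\eps}=\limsup_{\eps\to0}\frac{c_D(\eps)}{\log\frac1\eps\,\log\log\frac1\eps}=\infty.$$
\end{corollary}

\begin{proof}
When $M_{k+1}/M_k$ is bounded, part (ii) makes $c_D(2^{-k})$ comparable to $M_k$ for large $k$. This gives the examples, since $c_D$ is monotone. The last claim follows from part (i), because a summable monotone sequence is $o(1/k)$ and $\sum_k 1/(k\log k)$ diverges.
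\end{proof}

We also obtain information about the leading constant in the original problem; in particular Popa's constant $\frac12$ is not sharp. Let $\Pi_*(\eps)$ be defined like $\Pi(\eps)$, with $D,X$ now ranging over pairs in all complex unital Banach algebras.

\begin{theorem}\label{const}
For all sufficiently small $\eps>0$,
$$ 2\log\frac1\eps-2\log\log\frac1\eps-O(1)\leq\Pi_*(\eps)\leq\Pi(\eps)\leq125\log\frac1\eps.$$
Moreover, as $\eps\to0$, the ratios $\Pi(\eps)/\log\frac1\eps$ and $\Pi_*(\eps)/\log\frac1\eps$ have the same lower limit and the same upper limit.
\end{theorem}

Let us describe the proofs. As in \cite{tao}, our examples for one value of $\eps$ are block matrices of size comparable to $\log\frac1\eps$, whose commutator differs from the identity in a single block. We do not find them by perturbation, however. Suppose that $T$ and $T'$ are operators of norm $O(n)$ annihilated respectively by
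\begin{equation}\label{fg}
f(\lambda)\coloneqq\prod_{s=0}^{n-1}\left(\lambda+s+\tfrac12\right),\qquad g(\lambda)\coloneqq\prod_{s=0}^{n-1}\left(\lambda-s-\tfrac12\right).
\end{equation}
Then one can write down raising and lowering operators whose commutator is $1+T-T'$ on one block and $1$ on the others. To make $T-T'$ exponentially small, we take $T,T'$ to be the pole and zero operators, in the sense of realisation theory \cite{bgk}, of an operator-valued rational function which is exponentially close to $1$ on a large circle. That function is a product of three explicit $2\times2$ matrix functions. Infinite dimensionality enters, as in \cite{bp} and \cite{tao}, through the isometry $H\cong H\oplus H$.

Both parts of Theorem \ref{main} rest on the fact that an approximate solution $X$ limits the speed at which the resolvent norm of $D$ can change. The resolvent must blow up within a distance $O(\|D\|)$, and this gives (i). For (ii) we add up rescaled single scale examples acting on different factors of a tensor product. After each addition we make a small perturbation, chosen so that the speed limit is attained up to a constant. The perturbation is a standard one in the theory of pseudospectra \cite{te}.

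From now on all spaces are complex. This loses nothing in the lower bounds, since complexification preserves operator norms. Also, an example on any non-zero separable complex Hilbert space $H'$ can be moved to $H$, which is isometric to a direct sum of copies of $H'$ (viewed as a real space if $H$ is real). The function $c_D$ does not change in the process: one can replace a real-linear $X$ by its complex-linear part $\frac12(X-iXi)$, and compress it to one copy of $H'$.

\section{Proof of the single scale bounds}

In this section we prove Theorem \ref{const}, and record the building blocks needed for Theorem \ref{main}. The lower bound is a consequence of the following refinement of the argument of Wielandt and Popa.

\begin{proposition}[Lower bound]\label{lower}
Let $D,X$ lie in a unital Banach algebra, with $\|[D,X]-1\|\leq\eps$, and put $M\coloneqq\|D\|\|X\|$. Then
$$ \eps\geq\frac{e^{-(M+1)/2}}{2M+2}.$$
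\end{proposition}

\begin{proof}
We may assume that $\|X\|=1$, so that $a_n\coloneqq\|X^n\|$ is non-increasing and $a_0=1$. With $E\coloneqq[D,X]-1$ we have $[D,X^{n+1}]=(n+1)X^n+\sum_{i+j=n}X^iEX^j$, and hence
\begin{equation}\label{wiel}
a_n\leq\frac{2M}{n+1}a_{n+1}+\eps a_{\lceil n/2\rceil}.
\end{equation}
Take an integer $N\in[2M+1,2M+2]$, put $v_i\coloneqq i!/N^i$, and choose $0\leq n<N$ to maximise $\tau\coloneqq a_n/v_n$. Then $\tau\geq1$. Since $v_N=v_{N-1}$, the bound $a_i\leq\tau v_i$ holds for all $0\leq i\leq N$. Inserting it in \eqref{wiel} and writing $p\coloneqq\lfloor n/2\rfloor$, we obtain
$$ \eps\geq\left(1-\frac{2M}N\right)\frac{v_n}{v_{n-p}}\geq\frac1N\prod_{i=1}^p\frac{p+i}N\geq\frac1N\left(\frac{4p}{eN}\right)^p\geq\frac{e^{-N/4}}N.$$
Here we compared $\sum_{i=1}^p\log(p+i)$ with $\int_p^{2p}\log t\,dt$, and then used $x\log x-x\geq-1$ with $x=4p/N$.
\end{proof}

We turn to the construction. Let $m$ be a large natural number, set
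$$ n\coloneqq6m,\qquad R\coloneqq21n,$$
and let $f,g$ be given by \eqref{fg}. Let $\K$ be a separable infinite dimensional Hilbert space.

\begin{lemma}[A rational function close to the identity]\label{rational}
There is a $B(\K)$-valued rational function $F$ with $F(\infty)=1$ such that $fF$ and $gF^{-1}$ are polynomials, $F$ has a pole at every root of $f$, and
$$ \sup_{|\lambda|=R}\|F(\lambda)-1\|=O(0.342^m).$$
\end{lemma}

\begin{proof}
The numbers $\frac12,\frac32,\dots,n-\frac12$ form $3m$ pairs $\{a,n-a\}$. Divide them into sets $S_1,S_2,S_3$ consisting of $m$ pairs each, and put
$$ f_i(\lambda)\coloneqq\prod_{a\in S_i}(\lambda+a),\qquad g_i(\lambda)\coloneqq\prod_{a\in S_i}(\lambda-a).$$
On $|\lambda|>n$, let $\ell_i$ be the branch of $\log(g_i/f_i)$ that vanishes at infinity. For $\{i,j,k\}=\{1,2,3\}$ define
$$ \phi_i\coloneqq e^{-(\ell_j+\ell_k)/2},\qquad\psi_i\coloneqq e^{\ell_i+(\ell_j+\ell_k)/2},$$
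so that
\begin{equation}\label{cancel}
\phi_i\psi_i=g_i/f_i,\qquad\psi_i\phi_j\phi_k=1.
\end{equation}
Let $|\lambda|=t>n$ and $w(t)\coloneqq\frac{t+n}{t-n}$. By the superadditivity of $\operatorname{artanh}$ on $[0,1)$,
$$ |\ell_i(\lambda)|\leq2\sum_{a\in S_i}\operatorname{artanh}\frac at\leq2m\operatorname{artanh}\frac nt=m\log w(t).$$
Grouping the roots in pairs also shows that $|f_i(\lambda)|$ and $|g_i(\lambda)|$ lie between $(t(t-n))^m$ and $(t+n/2)^{2m}$. Thus $f_i\phi_i$ and $f_i\psi_i=g_i/\phi_i$ are bounded on $|\lambda|=t$ by
$$ A(t)\coloneqq\left((t+n/2)^2w(t)\right)^m.$$
We have $A(2n)=(18.75n^2)^m$ and $A(R)=(508.475n^2)^m$, so $\beta\coloneqq\sqrt{A(2n)A(R)}$ satisfies $A(2n)\leq\beta\leq(98n^2)^m$.

Expand at infinity to write
$$ f_i\phi_i=p_i+u_i,\qquad f_i\psi_i=q_i+v_i,$$
where $p_i,q_i$ are polynomials and $u_i,v_i$ vanish at infinity. The Cauchy estimates on $|\lambda|=2n$ give $|u_i|,|v_i|\leq A(2n)\sum_{j\geq1}(2/21)^j\leq A(2n)$ on $|\lambda|=R$. By \eqref{cancel}, the polynomial
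$$ d_i\coloneqq p_iq_i-f_ig_i=-u_if_i\psi_i-v_if_i\phi_i+u_iv_i$$
is bounded by $3\beta^2$ on that circle, and $d_i/f_i$ vanishes at infinity. Now set
$$ G_i\coloneqq\frac1{f_i}\begin{pmatrix}p_i&\beta\\ d_i/\beta&q_i\end{pmatrix},\qquad\text{so that}\qquad G_i^{-1}=\frac1{g_i}\begin{pmatrix}q_i&-\beta\\ -d_i/\beta&p_i\end{pmatrix}.$$
Then $G_i(\infty)=1$. On $|\lambda|=R$ we have $|f_i|\geq(420n^2)^m$, and therefore
\begin{equation}\label{near-diag}
\|G_i-\operatorname{diag}(\phi_i,\psi_i)\|=O((7/30)^m),\qquad\|\operatorname{diag}(\phi_i,\psi_i)\|\leq w(R)^{2m}=1.21^m.
\end{equation}

Split $\K=\K_1\oplus\K_2\oplus\K_3$ into infinite dimensional subspaces. Identifying $\K_i^\perp$ with $\K_i$ by a unitary, we let the scalar matrix $G_i$ act on $\K=\K_i^\perp\oplus\K_i$, and call the resulting function $F_i$. The matrix $\operatorname{diag}(\phi_i,\psi_i)$ becomes the operator equal to $\phi_i$ on $\K_i^\perp$ and to $\psi_i$ on $\K_i$. By \eqref{cancel}, the product of these three operators is $1$. Hence \eqref{near-diag} gives the required estimate for $F\coloneqq F_1F_2F_3$, since $\frac7{30}\cdot1.21^2<0.342$.

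Clearly $fF$ and $gF^{-1}$ are polynomials. At a root of $f_i$ the entry $\beta/f_i$ gives $F_i$ a pole, while the other two factors are holomorphic and invertible. So $F$ has a pole there too.
\end{proof}

\begin{lemma}[Realisation]\label{real}
There are operators $T,T'$ on a separable Hilbert space $H_0$ such that $T$ has minimal polynomial $f$, $g(T')=0$, and
$$ \|T\|\leq R,\qquad\|T-T'\|=O(m\,0.342^m).$$
\end{lemma}

\begin{proof}
Consider the Hardy space of functions $v(\lambda)=\sum_{j\geq1}v_j\lambda^{-j}$, $v_j\in\K$, with the norm of $L^2$ for normalised measure on $|\lambda|=R$. On this space define
$$ Tv\coloneqq\lambda v-v_1,\qquad T'v\coloneqq\lambda v-Fv_1=Tv-(F-1)v_1.$$
The norm bounds follow from Lemma \ref{rational} and $\|v_1\|\leq R\|v\|$. Multiplication by $F$ is invertible on this space and preserves the coefficient $v_1$, so $T'=FTF^{-1}$.

For a scalar polynomial $p$, the function $p(T)v$ is $pv$ with its polynomial part removed. Thus
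$$ H_0\coloneqq\ker f(T)\cap\ker g(T')$$
consists of those $v$ for which $fv$ and $gF^{-1}v$ are polynomials. It contains $(F-1)\xi$ for every $\xi\in\K$, and hence contains the range of $T-T'$. If $v\in H_0$, then $Tv\in\ker f(T)$ and $T'v\in\ker g(T')$ differ by an element of $H_0$, so both lie in $H_0$. We may therefore restrict $T,T'$ to $H_0$. Finally, if $p(T)$ vanishes on $H_0$, then $p(F-1)\xi$ is a polynomial for every $\xi$, so $p$ vanishes at every pole of $F$.
\end{proof}

\begin{proposition}[Raising and lowering operators]\label{ladder}
Let $m$ be sufficiently large and $\kappa\coloneqq132m+1$. There are operators $D,X$ on a separable Hilbert space, and a unit vector $\zeta$, such that
$$ \|D\|\leq\kappa,\qquad\|X\|\leq1,\qquad\|[D,X]-1\|\leq0.345^m,\qquad\|(D-\kappa)\zeta\|\leq110.$$
\end{proposition}

\begin{proof}
Take $T,T',H_0$ from Lemma \ref{real}, with $m$ so large that $\|T-T'\|\leq0.345^m$. For $0\leq s<n$ define
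$$ H_{s+1}\coloneqq\overline{(T+s+\tfrac12)H_s},\qquad H_{-s-1}\coloneqq\overline{(T'-s-\tfrac12)H_{-s}}.$$
The spaces $H_0\supset H_1\supset\cdots$ are $T$-invariant, and the spaces $H_0\supset H_{-1}\supset\cdots$ are $T'$-invariant. We have $H_n=H_{-n}=0$ and $H_{n-1}\neq0$. On the external direct sum $\bigoplus_{|s|\leq n}H_s$, define $X$ and $D$ by the following blocks, for $0\leq s<n$:
\begin{align*}
X&\colon H_s\to H_{s+1},& v&\mapsto\kappa^{-1}(T+s+\tfrac12)v,\\
D&\colon H_{s+1}\to H_s,& v&\mapsto\kappa v,\\
X&\colon H_{-s-1}\to H_{-s},& v&\mapsto v,\\
D&\colon H_{-s}\to H_{-s-1},& v&\mapsto(T'-s-\tfrac12)v.
\end{align*}
Since $\kappa=R+n+1$, we have $\|D\|\leq\kappa$ and $\|X\|\leq1$. The commutator is block diagonal, with
$$ DX-XD=\begin{cases}(T+s+\frac12)-(T+s-\frac12)=1&\text{on }H_s,\ s>0,\\ (T+\frac12)-(T'-\frac12)=1+T-T'&\text{on }H_0,\\ (T'-s+\frac12)-(T'-s-\frac12)=1&\text{on }H_{-s},\ s>0.\end{cases}$$

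To find $\zeta$, take a unit vector of $H_{n-1}$, and let $\xi_s$ be its copy in the summand $H_s$ for $0\leq s<n$. Then $D\xi_s=\kappa\xi_{s-1}$ for $s\geq1$. The unit vector $\zeta\coloneqq\sqrt{2/n}\sum_{s=1}^{n-1}\sin(\pi s/n)\xi_s$ satisfies
$$ (D-\kappa)\zeta=\kappa\sqrt{\frac2n}\,\sum_{s=0}^{n-1}\left(\sin\frac{\pi(s+1)}n-\sin\frac{\pi s}n\right)\xi_s,$$
which has norm at most $\sqrt2\pi\kappa/n\leq110$.
\end{proof}

Since $132/\log(1/0.345)<125$, this proves the upper bound in Theorem \ref{const}. Passing to $N\coloneqq(D-\kappa)/1100$ and $Y\coloneqq1100X$, and renaming $\kappa/1100$ as $\kappa$, we also obtain the form in which the construction is used in the next section.

\begin{corollary}[Building blocks]\label{block}
There is an absolute constant $C_1\geq1$ such that for every $0<\eps\leq\frac12$ there exist operators $N,Y$ on a separable Hilbert space, a unit vector $\zeta$, and $0<\kappa\leq C_1\log\frac1\eps$ with
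$$ \|N+\kappa\|\leq\kappa,\qquad\|N\zeta\|\leq\tfrac1{10},\qquad\|Y\|\leq C_1,\qquad\|[N,Y]-1\|\leq\eps.$$
\end{corollary}

The last assertion of Theorem \ref{const} follows from $\Pi_*\leq\Pi$ and the next proposition, on letting $\eps\to0$ and then $\eta\to0$. The proof is a renorming in the style of Rota and Strang \cite{rs}.

\begin{proposition}[From Banach algebras to Hilbert space]\label{transfer}
For each $0<\eta<1$ there is $C_\eta\geq1$ such that $\Pi(C_\eta\eps)\leq(1+\eta)^3\Pi_*(\eps)+C_\eta$ for all $0<\eps\leq\frac12$.
\end{proposition}

\begin{proof}
Suppose that $[D,X]=1+\eps z$ with $\|z\|\leq1$ in a unital Banach algebra, which we may take to be separable. Put $x\coloneqq X/\|X\|$, $y\coloneqq D/\|D\|$ and $M\coloneqq\|D\|\|X\|$. Let $S$ be the list consisting of $z$ and of $x^ay^b$ for $0\leq a,b\leq\ell$; it has $N\coloneqq(\ell+1)^2+1$ terms. With $\theta\coloneqq1/(1+\eta)$, we choose $\ell\geq1$, depending only on $\eta$, so that $2N\ell\theta^{2\ell}\leq\eta$.

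Take a linear functional $\varphi$ with $\|\varphi\|=\varphi(1)=1$, and define a Hilbertian seminorm on the algebra by
$$ |v|^2\coloneqq\sum_{j=0}^\infty(2N)^{-j}\sum_{w_1,\dots,w_j\in S}|\varphi(w_1\cdots w_jv)|^2\leq2\|v\|^2.$$
Then $|1|\geq1$, and $|wv|^2\leq2N|v|^2$ for $w\in S$. So $x,y,z$ act by left multiplication on the associated non-zero Hilbert space, with norms $O_\eta(1)$. Give this space the new Hilbert norm
$$ |v|_\theta^2\coloneqq\sum_{0\leq a,b<\ell}\theta^{2(a+b)}|x^ay^bv|^2,$$
which satisfies $|v|\leq|v|_\theta=O_\eta(|v|)$. Shifting the index $b$ gives
$$ \theta^2|yv|_\theta^2\leq|v|_\theta^2+2N\ell\theta^{2\ell}|v|^2\leq(1+\eta)|v|_\theta^2,$$
so $y$ now has norm at most $(1+\eta)^{3/2}$. Since $[y,x]=(1+\eps z)/M$, each $x^ay^bx-x^{a+1}y^b$ with $a,b<\ell$ has norm $O_\eta(1/M)$. Shifting the index $a$ therefore shows that $x$ has norm at most $(1+\eta)^{3/2}+O_\eta(1/M)$. As $z$ has norm $O_\eta(1)$, the pair $My,x$ proves the claim.
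\end{proof}

\section{Proof of main theorem}

For an element $A$ of a unital Banach algebra, let $a(A)$ be the largest real part of a point of its spectrum. Put $r_A(z)\coloneqq\|(z-A)^{-1}\|^{-1}$, with the value $0$ on the spectrum, and for $\alpha\in\R$ define
$$ \sigma_A(\alpha)\coloneqq\inf_{\Re z\geq\alpha}r_A(z).$$
This function is non-decreasing, and is positive exactly when $\alpha>a(A)$. By Neumann series we have $|r_{A+V}-r_A|\leq\|V\|$, whence
\begin{equation}\label{lip}
|\sigma_{A+V}(\alpha)-\sigma_A(\alpha)|\leq\|V\|.
\end{equation}
In particular $r_A$ and $\sigma_A$ are $1$-Lipschitz, and $\sigma_A(\alpha)\geq\alpha-\|A\|$. For $\alpha>a(A)$ the maximum principle shows that the infimum is attained on the line $\Re z=\alpha$. By the three lines theorem, $\log\sigma_A$ is concave on $(a(A),\infty)$. Since it tends to infinity, it is strictly increasing there.

\begin{lemma}[Speed limit]\label{speed}
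If $\|[A,X]-1\|\leq\eps$, then for all $\alpha\in\R$ and $s\geq0$,
$$ \sigma_A(\alpha+s)\leq e^{2s\|X\|}\left(\sigma_A(\alpha)+\eps s\right).$$
\end{lemma}

\begin{proof}
Write $[A,X]=1+E$ and $G(z)\coloneqq(z-A)^{-1}$. Then $[G,X]=G[A,X]G$, so
$$ \|G'\|=\|G^2\|=\|[G,X]-GEG\|\leq2\|X\|\|G\|+\eps\|G\|^2.$$
For fixed $z$, the Lipschitz function $u(s)\coloneqq r_A(z+s)$ therefore obeys $u'\leq2\|X\|u+\eps$ wherever it is positive and differentiable. The same holds at its zeros, where the derivative vanishes if it exists. Gronwall's inequality gives $u(s)\leq e^{2s\|X\|}(u(0)+\eps s)$, and we take the infimum over $\Re z\geq\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $M_k\coloneqq c_D(2^{-k})$. This sequence is non-decreasing, and we may assume $M_1<\infty$, in which case $2\|D\|M_1\geq\frac12$. For each $k$ with $M_k$ finite, define $\alpha_k<\beta_k$ by
$$ \sigma_D(\alpha_k)=\frac{2^{-k-1}}{M_k},\qquad\sigma_D(\beta_k)=\frac{2^{-k}}{M_k}.$$
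The intervals $(\alpha_k,\beta_k)$ are disjoint. They lie in $[-\|D\|,3\|D\|]$, because $\alpha_k>a(D)$ and $\beta_1-\|D\|\leq\sigma_D(\beta_1)\leq2\|D\|$. With $u\coloneqq M_k(\beta_k-\alpha_k)$, Lemma \ref{speed} gives $1\leq e^{2u}(\frac12+u)$, which forces $u\geq\frac16$. Adding up the lengths of the intervals gives $\sum_k1/(6M_k)\leq4\|D\|$.
\end{proof}

For part (ii) we need to follow $\sigma_A$ through two operations on Hilbert space operators.

\begin{lemma}[Moving the spectrum]\label{move}
If $A$ is a Hilbert space operator and $\sigma_A(\alpha)=\delta>0$, then there is $V$ with $\|V\|=\delta$ and $a(A+V)=\alpha$.
\end{lemma}

\begin{proof}
Choose $z$ with $\Re z=\alpha$ and $r_A(z)=\delta$. In the polar decomposition $z-A=U|z-A|$, the operator $U$ is unitary and $\delta$ is the least point of the spectrum of $|z-A|$. With $V\coloneqq\delta U$, the operator $z-A-V=U(|z-A|-\delta)$ is not invertible. For $\alpha'>\alpha$, on the other hand, \eqref{lip} gives $\sigma_{A+V}(\alpha')\geq\sigma_A(\alpha')-\delta>0$.
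\end{proof}

For Hilbert space operators $A,N$ we write $A\boxplus N\coloneqq A\otimes1+1\otimes N$.

\begin{lemma}[Adding a tensor factor]\label{tensor}
Suppose that $\|N+\kappa\|\leq\kappa$ for some $\kappa>0$, and let $\zeta$ be a unit vector in the space of $N$. If $s>0$ and $\alpha-s>a(A)$, then
$$ \frac1{\sigma_A(\alpha)}-\frac{\|N\zeta\|}{s\,\sigma_A(\alpha-s)}\leq\frac1{\sigma_{A\boxplus N}(\alpha)}\leq\frac1{\sigma_A(\alpha)}.$$
\end{lemma}

\begin{proof}
Let $\Delta$ be the disc $|\mu+\kappa|\leq\kappa$, which contains $0$ and lies in $\Re\mu\leq0$. If $Q(\mu)=\sum_jQ_j(\mu+\kappa)^j$ is operator-valued and holomorphic near $\Delta$, put $Q(N)\coloneqq\sum_jQ_j\otimes(N+\kappa)^j$. This assignment is multiplicative, and
$$ \|Q(N)\|\leq\sup_{\mu\in\Delta}\|Q(\mu)\|.$$
This is von Neumann's inequality with operator coefficients, which follows from Sz.-Nagy's theorem that the contraction $(N+\kappa)/\kappa$ has a unitary power dilation (see \cite[Chapter 1]{paulsen}).

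Fix $z$ with $\Re z\geq\alpha$, let $G$ be the resolvent of $A$, and take $Q(\mu)\coloneqq G(z-\mu)$. Then $Q(N)=(z-A\boxplus N)^{-1}$, which gives the second inequality. Next write $Q(\mu)=G(z)+P(\mu)\mu$. By the Cauchy estimates,
$$ \sup_{\mu\in\Delta}\|P(\mu)\|\leq\sup_{\Re w\geq\alpha}\|G'(w)\|\leq\frac1{s\,\sigma_A(\alpha-s)}.$$
For every vector $v$ we have $G(z)v\otimes\zeta=Q(N)(v\otimes\zeta)-P(N)(v\otimes N\zeta)$. Taking norms, and then suprema over $z$ and over unit vectors $v$, gives the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
With $C_1$ as in Corollary \ref{block}, put $C_2\coloneqq5C_1e^{2C_1}$. Fix an integer $r$ with $2^r>100C_2$, and set $L\coloneqq6r+1$ and $b\coloneqq2^L=2\cdot8^{2r}$. All of these are absolute constants, and $b\geq100$.

\smallskip
\emph{Step 1: rounding the sequence.} For $i\geq1$, let $\mu_i$ be the largest integer power of $b$ not exceeding $M_{(i-1)L+1}$, with $\mu_i=\infty$ if that term is infinite. Let $\nu_1<\nu_2<\cdots$ be the distinct finite values of the $\mu_i$. If there are only $J\geq0$ of them, the construction below stops after $J$ stages, and we put $\nu_{J+1}\coloneqq\infty$. Since $M_k\to\infty$, each finite $\nu_j$ has a last index $i_j$ with $\mu_{i_j}=\nu_j$. Put $i_0\coloneqq0$ and
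$$ \eps_j\coloneqq\frac{b^{-i_j}}{5C_1}.$$
Then $\nu_{j+1}\geq b\nu_j$ and $\eps_j\leq\eps_{j-1}/b$, and
\begin{equation}\label{sum}
\sum_{j\geq1}\frac{i_j}{\nu_j}=\sum_{i\geq1}\ \sum_{j:\,i_j\geq i}\frac1{\nu_j}\leq\sum_{i\geq1}\frac2{\mu_i}\leq2b\sum_{k\geq1}\frac1{M_k}.
\end{equation}
For $j\geq1$, let $N_j,Y_j,\zeta_j,\kappa_j$ be given by Corollary \ref{block} with $\eps=\eps_j$, on a space $H^{(j)}$.

\smallskip
\emph{Step 2: the induction.} We construct operators $A_j$ on $H^{(1)}\otimes\dots\otimes H^{(j)}$ and scales $s_j$ such that, with $a_j\coloneqq a(A_j)$,
\begin{equation}\label{inv}
\frac{\eps_js}{100}\leq\sigma_{A_j}(a_j+s)\leq C_2\eps_js\qquad\text{for }0<s<s_j,
\end{equation}
and, when $j\geq1$,
\begin{equation}\label{scale}
\frac{C_1}{\nu_j}\leq s_j\leq\frac{bC_1}{2\nu_j}\leq\frac{s_{j-1}}2.
\end{equation}
We start with $A_0\coloneqq0$ on $\C$ and $s_0\coloneqq\infty$. Here $\sigma_{A_0}(s)=s$, so \eqref{inv} holds.

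Suppose that stage $j-1$ is complete, and abbreviate $\sigma(s)\coloneqq\sigma_{A_{j-1}}(a_{j-1}+s)$. We first select a scale at which $\sigma$ grows regularly; this is what keeps the constants in \eqref{inv} from deteriorating. Let $t_i\coloneqq8^iC_1/\nu_j$ for $0\leq i\leq2r$, and note that $t_{2r}=bC_1/(2\nu_j)\leq s_{j-1}/2$. By \eqref{inv} and the choice of $r$, the product of any $r$ consecutive ratios $\gamma_i\coloneqq\sigma(t_{i+1})/\sigma(t_i)$ lies between $4^r$ and $16^r$. Hence one of $\gamma_0,\dots,\gamma_{r-1}$ is at most $16$, and one of the $r$ ratios after it is at least $4$. Taking the first such later ratio, we find $i$ with $\gamma_i\leq16$ and $\gamma_{i+1}\geq4$. Set $s_j\coloneqq t_i$, so that \eqref{scale} holds, and put
$$ p_j\coloneqq a_{j-1}+8s_j,\qquad q_j\coloneqq a_{j-1}+64s_j,\qquad h_j\coloneqq\sigma(8s_j),\qquad\delta_j\coloneqq\eps_js_j.$$
Thus $\sigma(s_j)\geq h_j/16$ and $\sigma(64s_j)\geq4h_j$, while \eqref{inv} gives
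\begin{equation}\label{height}
h_j\geq0.08\,\eps_{j-1}s_j\geq8\delta_j.
\end{equation}
Let $N,\zeta$ be any pair as in Lemma \ref{tensor} with $\|N\zeta\|\leq s_j/5$. Applying that lemma at $\alpha=p_j$ and at $\alpha=q_j$, with $s=7s_j$, and using $16/35<1/2$, we obtain
\begin{equation}\label{double}
h_j\leq\sigma_{A_{j-1}\boxplus N}(p_j)\leq2h_j,\qquad\sigma_{A_{j-1}\boxplus N}(q_j)\geq4h_j.
\end{equation}

In particular \eqref{double} holds for $B\coloneqq A_{j-1}\boxplus s_jN_j$. Define $a_j$ by $\sigma_B(a_j)=\delta_j$; by \eqref{height} we have $a_j<p_j$. Lemma \ref{move} provides $V_j$ with $\|V_j\|=\delta_j$ such that
$$ A_j\coloneqq B+V_j$$
has $a(A_j)=a_j$.

We check \eqref{inv}. By \eqref{double}, the concave function $\log\sigma_B$ has average slope at least $\frac{\log2}{56s_j}\geq\frac1{100s_j}$ on $[p_j,q_j]$. It therefore has at least this slope throughout $[a_j,p_j]$. For $0<s<s_j$ it follows that
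$$ \sigma_B(a_j+s)\geq\min\left(\delta_je^{s/(100s_j)},\,h_j\right)\geq\delta_j+\frac{\eps_js}{100},$$
and the lower bound in \eqref{inv} follows from \eqref{lip}. For the upper bound, let $X_j$ be the operator $Y_j/s_j$ acting on the $j$th tensor factor. Then
$$ \|X_j\|\leq C_1/s_j,\qquad\|[A_j,X_j]-1\|\leq\eps_j+2\delta_j\|X_j\|\leq3C_1\eps_j.$$
Since $\sigma_{A_j}(a_j)=0$, Lemma \ref{speed} gives the upper bound, closing the induction.

\smallskip
\emph{Step 3: the operator $D$.} We work on the tensor product of all the $H^{(j)}$, formed with respect to the unit vectors $\zeta_j$ if there are infinitely many factors. This space is separable. Operators on some of the factors are tensored with the identity on the others, which changes neither their norms nor their functions $\sigma$. Define
$$ D\coloneqq\sum_{j\geq1}(s_jN_j+V_j).$$
We have $\|N_j\|\leq2\kappa_j=O(i_j)$ and $\|V_j\|\leq s_j=O(1/\nu_j)$. By \eqref{sum}, the series converges in norm, and $\|D\|=O(\sum_k1/M_k)$. By \eqref{scale} we also have
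\begin{equation}\label{tails}
\sum_{i\geq j}s_i\leq2s_j,\qquad\sum_{i\geq j}\|V_i\|\leq2\delta_j.
\end{equation}

The operator $X_j$ commutes with $N_i$ for $i\neq j$ and with $V_i$ for $i<j$. Therefore
$$ \|[D,X_j]-1\|\leq\eps_j+4\delta_j\|X_j\|\leq5C_1\eps_j=b^{-i_j},$$
and since $\|X_j\|\leq C_1/s_j\leq\nu_j$, we conclude that
\begin{equation}\label{cheap}
c_D(b^{-i_j})\leq\nu_j.
\end{equation}

In the other direction, we claim that
\begin{equation}\label{dear}
c_D\left(\frac{\eps_{j-1}}{1000}\right)\geq\frac{\nu_j}{300bC_1}.
\end{equation}
Suppose first that $\nu_j$ is finite. On the tensor factors with index $i\geq j$, put $N\coloneqq\sum_{i\geq j}s_iN_i$ and $\zeta\coloneqq\bigotimes_{i\geq j}\zeta_i$. Then $\|N+\kappa\|\leq\kappa$ with $\kappa\coloneqq\sum_{i\geq j}s_i\kappa_i<\infty$, and $\|N\zeta\|\leq s_j/5$ by \eqref{tails}. So \eqref{double} applies to $N$. By \eqref{tails} and \eqref{height}, the operator $D$ is within $h_j/4$ of $A_{j-1}\boxplus N$, and \eqref{lip} yields
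$$ \sigma_D(p_j)\leq\tfrac94h_j,\qquad\sigma_D(q_j)\geq\tfrac{15}4h_j.$$
If $\|[D,X]-1\|\leq\eps_{j-1}/1000$, then Lemma \ref{speed} and \eqref{height} give
$$ \tfrac{15}4h_j\leq e^{112s_j\|X\|}\left(\tfrac94h_j+0.056\,\eps_{j-1}s_j\right)\leq3h_je^{112s_j\|X\|}.$$
Hence $\|X\|\geq1/(600s_j)$, and \eqref{dear} follows from \eqref{scale}. In the remaining case $j=J+1$ we have $D=A_J$. Letting $s\to0$ in \eqref{inv} and in Lemma \ref{speed} shows that $\|[D,X]-1\|\geq\eps_J/100$ for every $X$, so both sides of \eqref{dear} are infinite.

\smallskip
\emph{Step 4: conclusion.} Given $k\geq1$, choose $i$ with $(i-1)L<k\leq iL$. If $M_k$ is finite, then $\mu_i=\nu_j\leq M_k$ for some $j$ with $i_j\geq i$. As $b^{-i_j}\leq2^{-k}$, the bound \eqref{cheap} gives $c_D(2^{-k})\leq M_k$.

For the reverse bound, write $\mu_{i+1}=\nu_j$, where this value may be infinite. Then $M_k\leq M_{iL+1}\leq b\nu_j$. Also $i_{j-1}\leq i$, so $\eps_{j-1}\geq2^{-k}/(5bC_1)$. By \eqref{dear},
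$$ M_k\leq300b^2C_1\,c_D\left(\frac{2^{-k}}{5000bC_1}\right),$$
and the theorem follows for a sufficiently large $C$.
\end{proof}

\section{Open questions}

We have not determined the leading constant in the single scale problem, and we do not know whether $\Pi(\eps)/\log\frac1\eps$ converges. Theorem \ref{const} places its limit points in $[2,125]$, and we have no reason to think that either endpoint is sharp. By Proposition \ref{transfer}, one may look for better examples in any Banach algebra. One possible source of improvement is Lemma \ref{rational}, where the poles are shared among three factors, each of which is approximated separately.

Theorem \ref{main} describes the cost functions up to constant factors in both the value and the argument. Since every $c_D$ is convex, some change in the argument is unavoidable if one wants to match an arbitrary monotone function at every $\eps$. Convexity does not obstruct matching at the points $2^{-k}$ alone. We do not know whether $c_D(2^{-k-C})$ can be replaced by $c_D(2^{-k})$ in Theorem \ref{main}(ii). This affects the order of growth only when $M_{k+1}/M_k$ is unbounded.

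\end{document}
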